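\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{que}[equation]{Question}

\begin{document}

\title{A birational Kirchberg--Phillips theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal right ring of quotients of a prime, right nonsingular algebra of countable dimension without uniform right ideals depends only on its extended centroid. Thus, over any field, all central simple algebras of countable dimension that are not right Goldie have the same maximal ring of quotients. In particular, $L_2$, its Cuntz splice, $L_2\otimes L_2$ and $L_\infty$ become isomorphic after localization, and Kirchberg's absorption and embedding theorems have algebraic versions with no nuclearity hypothesis. The same method shows that all separable, simple, unital, infinite-dimensional $C^*$-algebras have isomorphic regular monotone completions and isomorphic injective envelopes.
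\end{abstract}

\maketitle

\section{Introduction}

The classification of purely infinite simple nuclear $C^*$-algebras \cite{Phil} rests on three facts about the Cuntz algebra $\cO_2$. It is isomorphic to $\cO_2\otimes\cO_2$ \cite{Ror}, it absorbs every simple, separable, unital, nuclear $C^*$-algebra, and it contains every separable exact one \cite{KP}. Its algebraic counterpart over a field $k$ is the Leavitt algebra $L_2$, the universal algebra which is isomorphic as a right module to the direct sum of two copies of itself. Ara and Corti\~nas \cite{AC} used Hochschild homology to show that $L_2$ and $L_2\otimes L_2$ are not Morita equivalent, although both have trivial $K$-theory. They concluded that $K$-theory cannot classify a class of algebras which contains the purely infinite simple unital Leavitt path algebras and is closed under tensor products. Similar failures have since been found for $*$-algebras over the integers \cite{BS} and for $L^p$-operator algebras \cite{CGT,GG}. There is a positive result up to polynomial homotopy \cite{CM}, but it concerns only Leavitt path algebras. One is left with the question of whether some purely algebraic completion restores the theorems of Elliott and Kirchberg.

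\medskip

We show here that the maximal right ring of quotients $Q(R)$ does so, over every field and for a much larger class of rings. Let $M_{2^\infty}(k)=\varinjlim M_{2^n}(k)$ and put
\[
\cQ_k=Q(M_{2^\infty}(k)).
\]
Let $R$ be a prime, right nonsingular ring which is countable, or of countable dimension over a field. If $R$ has a uniform right ideal, it is classical that $Q(R)$ is the endomorphism ring of a vector space over a division ring. We prove that \emph{in every other case $Q(R)\cong\cQ_K$, where $K$ is the extended centroid of $R$} (Theorem \ref{thm:main}). Thus outside the classical case the center is the only invariant of $Q(R)$.

It follows that $Q(A\otimes L_2)\cong Q(L_2)$ for every central simple algebra $A$ of countable dimension, and that all tensor products of purely infinite simple unital Leavitt path algebras of countable graphs have this same ring of quotients (Corollary \ref{cor:absorb}). It also follows that a countable domain which is not right Ore has the same maximal right ring of quotients as a free algebra (Example \ref{exa:domain}). For purely infinite algebras we obtain a two-sided statement. Every central, purely infinite simple algebra of countable dimension with $[1]=0$ in $K_0$ is both a left and a right ring of quotients of a copy of $M_{2^\infty}(k)$ (Corollary \ref{cor:order}). The ring $\cQ_k$ contains every algebra of countable dimension. Its $K$-theory and its Hochschild homology vanish (Proposition \ref{prop:K}), so the obstruction of \cite{AC} disappears there.

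\medskip

For $C^*$-algebras, the role of $Q(R)$ is played by Hamana's injective envelope $I(A)$ and regular monotone completion $\overline A$ \cite{Ham1,Ham2}. Wright \cite{Wri} showed that if $A$ is separable, simple, unital and infinite-dimensional, then $\overline A$ is a type III $AW^*$-factor which is not a von Neumann algebra. As far as we know, it has remained open whether this factor depends on $A$; see \cite{SW} for background. We prove that neither $\overline A$ nor $I(A)$ does (Theorem \ref{thm:cstar}).

\medskip

The closest precedent, and the model for both theorems, is the result of Sullivan, Weiss and Wright \cite{SWW} that all generically ergodic actions of countable groups on perfect Polish spaces are orbit equivalent modulo meagre sets. Here there is no group action and no distinguished diagonal. Their place is taken by Proposition \ref{prop:frame}, which is related to Martindale's lemma \cite{Mar} and to excision of states \cite{AAP}. The idea of capturing finitely many elements in a matrix algebra on a small idempotent appears in Popa's proof of hyperfiniteness \cite{Pop}. In ring theory, $Q(R)$ was known in many cases to be simple and directly infinite \cite{GH,HO}, and there is a uniqueness theorem for rank completions of ultramatricial algebras \cite{ACl}. We have not found a uniqueness theorem in the directly infinite case.

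Our results concern rings of quotients. They do not decide whether $L_2$ is itself isomorphic to its Cuntz splice $L_{2-}$; for that question see \cite{CH}. We refer to \cite{Lam,Good} for rings of quotients and regular rings, and to \cite{AAS} for Leavitt path algebras.

\medskip

\paragraph{\em Notations.} Throughout, $k$ is a field. Rings are unital, subrings share the unit, and modules are right modules. Algebras and tensor products are over $k$ unless another field is named, and an algebra is \emph{central} if its center is $k$. For idempotents we write $e\le f$ if $e=fef$, and $e\sim f$ if $e=st$ and $f=ts$ for some $s,t$.

\section{Diffuse algebras}

Call an algebra $S$ \emph{diffuse} if it has the following properties.
\begin{itemize}
\item[(D1)] $S$ is prime, and each nonzero right ideal contains a nonzero idempotent.
\item[(D2)] Each nonzero idempotent is a sum of two nonzero orthogonal idempotents.
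\item[(D3)] For each nonzero idempotent $e$, the center of $eSe$ is $ke$.
\end{itemize}

\begin{lem}\label{lem:basic}
Let $S$ be diffuse, and let $e,f,f_1,\dots,f_m$ be nonzero idempotents.
\begin{itemize}
\item[i)] If $0\ne x\in eSf$, there is $0\ne t\in fSe$ with $txt=t$. Then $xt\le e$ and $tx\le f$ are equivalent nonzero idempotents.
\item[ii)] There is a nonzero idempotent $f'\le f$ which is equivalent to a subidempotent of each $f_i$.
\item[iii)] For each $x\in S$ there are nonzero idempotents $e'\le e$ and $f'\le f$ with $e'xf'=0$.
\end{itemize}
\end{lem}

\begin{proof}
For i), choose $s$ such that $xs$ is a nonzero idempotent, and put $t=fsxse$. Then $txt=t$ and $xtxs=xs\ne0$. Part ii) follows from i) by induction on $m$, because $f_iSf'\ne0$ for every nonzero idempotent $f'$.

For iii) we may assume that $0\ne x\in eSf$. Take $t$ as in i) and write $xt=e_1+e_2$, with $e_1,e_2$ nonzero orthogonal idempotents. Put $e'=e_1$ and $f'=te_2x$. Then $f'\le f$ is an idempotent, it is nonzero because $xf't=e_2$, and $e'xf'=e_1e_2x=0$.
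\end{proof}

\begin{lem}\label{lem:excise}
Let $S$ be diffuse, $W\subset S$ a finite-dimensional subspace, and $0\ne w\in W$. There are a nonzero idempotent $f$ and elements $y\in fS$, $a\in Sf$ such that
\[
ywa=f,\qquad yWa\subset kf.
\]
\end{lem}

\begin{proof}
Choose $t\neq0$ with $twt=t$. The first equation holds for $y=t$ and $a=f=tw$. We now treat the elements of a basis of $W$ one at a time. It is enough to show that for every $c\in fSf$ there are a nonzero idempotent $f'$ and elements $y'\in f'Sf$, $a'\in fSf'$ with
\begin{equation}\label{eq:step}
y'a'=f',\qquad y'ca'\in kf'.
\end{equation}
Indeed, replacing $(f,y,a)$ by $(f',y'y,aa')$ then preserves all the relations already obtained.

Suppose first that $(f-e)ce=0$ for all idempotents $e\le f$. Applying this to $e$ and to $f-e$, we see that $c$ commutes with all these idempotents. Fix one, $e$, different from $0$ and $f$. If $n\in eS(f-e)$, then $e+n$ is an idempotent, so $c$ commutes with $n$. For $s\in eSe$ we get
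\[
[c,s]n=[c,sn]-s[c,n]=0.
\]
Since $[c,s]\in eSe$ and $S$ is prime, $[c,s]=0$. Exchanging $e$ and $f-e$, we find that $c$ is central in $fSf$. So $c\in kf$, and \eqref{eq:step} holds with $y'=a'=f'=f$.

Otherwise $x=(f-e)ce\ne0$ for some idempotent $e\le f$. Choose $0\ne t\in eS(f-e)$ with $txt=t$, and put $f'=tx=tce\le e$. Then $tf'=0$ and $tcf'=f'$. Hence
\[
a'=f',\qquad y'=f'-f'cf't
\]
satisfy $y'a'=f'$ and $y'ca'=0$.
\end{proof}

\begin{prop}\label{prop:frame}
Let $S$ be diffuse, and let $w_1,\dots,w_m\in S$ be linearly independent. There are a nonzero idempotent $f$ and elements $a\in Sf$, $y_1,\dots,y_m\in fS$ such that
\begin{equation}\label{eq:frame}
y_iw_ja=\delta_{i,j}f\qquad(1\le i,j\le m).
\end{equation}
\end{prop}

\begin{proof}
Let $W$ be the span of the $w_j$. A triple $(f,y,a)$ as in Lemma \ref{lem:excise} defines a functional $\omega\in W^*$ by $yva=\omega(v)f$. By that lemma these functionals have no common kernel. So we can choose triples $(f_i,y_i,a_i)$, $1\le i\le m$, whose functionals $\omega_i$ form a basis of $W^*$.

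If $0\ne e\le f_i$, the triple $(e,ey_i,a_ie)$ also defines $\omega_i$. Applying Lemma \ref{lem:basic}(iii) successively to the elements $y_iw_la_j$ with $i\ne j$, we may therefore assume that
\[
y_iWa_j=0\qquad(i\ne j).
\]
Shrinking again, by Lemma \ref{lem:basic}(ii), we may assume that all the $f_i$ are equivalent to one idempotent $f$. Write $f_i=s_it_i$ and $f=t_is_i$ with $s_i\in f_iSf$ and $t_i\in fSf_i$, and put $a=\sum_ja_js_j$. Then $t_iy_iva=\omega_i(v)f$ for all $v\in W$. Suitable linear combinations of the $t_iy_i$ give \eqref{eq:frame}.
\end{proof}

Observe that \eqref{eq:frame} persists if $(f,y_i,a)$ is replaced by $(e,ey_i,ae)$ for a nonzero idempotent $e\le f$. We refer to this as \emph{shrinking} $f$.

\begin{exa}\label{exa:pis}
A ring $S$ is \emph{purely infinite simple} if it is not a division ring and for each $b\ne0$ there are $x,y$ with $xby=1$. We use the following facts from \cite[\S\S1--2]{AGP}. Nonzero corners of such a ring are purely infinite simple. Each nonzero finitely generated projective module is isomorphic to a proper direct summand of any other. Two such modules with the same class in $K_0(S)$ are isomorphic. Since the center is a Morita invariant, it follows that every central, purely infinite simple algebra is diffuse.
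\end{exa}

\section{Maximal rings of quotients}

An overring $T$ of a right nonsingular ring $R$ is a \emph{right ring of quotients} of $R$ if for each $0\ne t\in T$ there is $r\in R$ with $0\ne tr\in R$. The largest one is $Q(R)$. We recall the following from \cite[\S\S13--14]{Lam} and \cite[Chapter 9]{Good}.
\begin{itemize}
\item[(Q1)] $Q(R)$ is von Neumann regular and right self-injective. If $T$ is a right ring of quotients of $R$, then $T$ is right nonsingular and $Q(T)=Q(R)$. This applies to every ring between $R$ and $Q(R)$.
\item[(Q2)] If $R$ is prime, so is $Q(R)$. The center of $Q(R)$ is then a field, the \emph{extended centroid} of $R$. If $R$ is simple, this field is the center of $R$.
\item[(Q3)] $R$ has a uniform right ideal if and only if $Q(R)$ has nonzero socle. For prime $R$, this happens if and only if $Q(R)\cong\End(V_D)$ for a nonzero vector space $V$ over a division ring $D$.
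\end{itemize}
Simple rings, regular rings and domains are right nonsingular.

\begin{prop}\label{prop:typeIII}
Let $R$ be a prime, right nonsingular algebra of countable dimension, with extended centroid $k$ and without uniform right ideals. Then $Q=Q(R)$ is central and purely infinite simple, and $eQ\cong Q$ for every nonzero idempotent $e$. In particular, $[1]=0$ in $K_0(Q)$.
\end{prop}

\begin{proof}
We first check that $Q$ is diffuse. It is prime and regular with zero socle, which gives (D1) and (D2). For (D3), let $c$ be central in $eQe$. If $\sum x_iey_i=0$, then
\[
eq\sum x_icy_i=ceq\sum x_iey_i=0\qquad(q\in Q),
\]
and so $\sum x_icy_i=0$. Thus $\sum x_iey_i\mapsto\sum x_icy_i$ is a well-defined bimodule map $QeQ\to Q$. By self-injectivity it is left multiplication by some $z\in Q$. We have $[z,q]QeQ=0$ for all $q$, so $z$ is central and $c=ze\in ke$.

Now fix a nonzero idempotent $e$. Write $R$ as a union of finite-dimensional subspaces $W_n$, $n\ge1$, and put $m_n=\dim W_n$. Apply Proposition \ref{prop:frame} to a basis of $W_n$, obtaining $f_n$ and $a_n$. By \eqref{eq:frame}, the right ideal $I_n=W_na_nQ$ is isomorphic to $(f_nQ)^{m_n}$, and $ra_n\ne0$ for $0\ne r\in W_n$.

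By (D2) there are nonzero orthogonal idempotents $e_{n,j}\le e$, for $n\ge1$ and $1\le j\le m_n$. Shrinking $f_n$, we may assume that it is equivalent to a subidempotent of each of $e_{n,1},\dots,e_{n,m_n}$. Then the external direct sum $\bigoplus_nI_n$ embeds in $eQ$. As $Q$ is injective, the sum map $\bigoplus_nI_n\to Q$ extends to a map $\pi\colon eQ\to Q$.

Each nonzero right ideal of $Q$ contains a nonzero element $r$ of some $W_n$, and hence contains the nonzero element $ra_n$ of $I_n$. So the image of $\pi$ is essential in $Q$. It is also a principal right ideal, hence a direct summand. Therefore $\pi$ is onto, that is, $xey=1$ for some $x,y$. Since every principal right ideal is generated by an idempotent, $Q$ is purely infinite simple.

Finally, the injective modules $Q$ and $eQ$ embed in each other, so they are isomorphic by Bumby's theorem \cite{Bum}. Taking $e\ne0,1$ we get $Q\cong Q\oplus Q$, whence $[1]=0$.
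\end{proof}

\section{The uniqueness theorem}

\begin{lem}\label{lem:matrix}
Let $S$ be a central, purely infinite simple algebra with $[1]=0$ in $K_0(S)$, and let $W\subset S$ be a finite-dimensional subspace. There are a subalgebra $M\cong M_{2^r}(k)$, $r\ge1$, and an element $u\in M$ such that:
\begin{itemize}
\item[i)] the centralizer of $M$ in $S$ is isomorphic to $S$;
\item[ii)] the map $w\mapsto wu$ is injective on $W$ and takes $W$ into $M$.
\end{itemize}
\end{lem}

\begin{proof}
Enlarging $W$, we may choose a basis $w_1=1,w_2,\dots,w_m$. Take $f,a,y_i$ as in Proposition \ref{prop:frame}, and shrink $f$ to a proper subidempotent equivalent to $1$. Put $c_i=w_ia$, so that $y_ic_j=\delta_{i,j}f$. Then $g=\sum_{i\le m}c_iy_i$ is an idempotent of class $m[f]=0$. It is different from $1$, because it is a proper subidempotent of the corresponding sum formed before shrinking.

Choose $r$ with $2^r>m$. The modules $(1-g)S$ and $(fS)^{2^r-m}$ are nonzero and have class $0$, so they are isomorphic. We can thus extend our families to elements $c_i\in Sf$ and $y_i\in fS$, $1\le i\le2^r$, with
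\[
y_ic_j=\delta_{i,j}f,\qquad\sum_ic_iy_i=1.
\]
The $e_{i,j}=c_iy_j$ are matrix units. Let $M$ be their span. Its centralizer is isomorphic to $e_{1,1}Se_{1,1}\cong fSf\cong S$. For $u=e_{1,1}=ay_1$ we have $w_iu=e_{i,1}$, which proves ii).
\end{proof}

\begin{thm}\label{thm:dense}
Let $S$ be a central, purely infinite simple algebra with $[1]=0$ in $K_0(S)$, and let $R\subset S$ be a subalgebra of countable dimension. There is a subalgebra $U\cong M_{2^\infty}(k)$ of $S$ such that the subalgebra $T$ generated by $R$ and $U$ is both a right and a left ring of quotients of $U$.
\end{thm}

\begin{proof}
Let $r_1,r_2,\dots$ span $R$. We construct a strictly increasing chain $k=U_0\subset U_1\subset\cdots$ of subalgebras of $S$. Each $U_n$ will be a full matrix algebra whose size is a power of $2$ and whose centralizer $S_n$ is isomorphic to $S$.

Suppose that $U_n$ is given, so that $S=U_n\otimes S_n$. Let $V_n$ be the span of all products of at most $n$ elements of $U_n\cup\{r_1,\dots,r_n\}$. This space is finite-dimensional, so $V_n\subset U_n\otimes W$ for a finite-dimensional subspace $W\subset S_n$.

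If $n$ is even, apply Lemma \ref{lem:matrix} to $W\subset S_n$, obtaining $M$ and $u$, and put $U_{n+1}=U_n\otimes M$. Right multiplication by $u$ acts only on the second factor of $U_n\otimes W$. Hence it maps $V_n$ injectively into $U_{n+1}$. If $n$ is odd, apply the lemma to the opposite algebra of $S_n$, which satisfies the same hypotheses. We obtain $U_{n+1}$ and an element $v\in U_{n+1}$ such that left multiplication by $v$ maps $V_n$ injectively into $U_{n+1}$.

Put $U=\bigcup_nU_n\cong M_{2^\infty}(k)$. The spaces $V_n$ increase, and their union is $T$. So for each $0\ne t\in T$ there are $u,v\in U$ with $0\ne tu\in U$ and $0\ne vt\in U$.
\end{proof}

\begin{thm}\label{thm:main}
Let $R$ be a prime, right nonsingular ring which is countable, or of countable dimension over a field. Let $K$ be its extended centroid. Then exactly one of the following holds.
\begin{itemize}
\item[i)] $R$ has a uniform right ideal, and $Q(R)\cong\End(V_D)$ for a vector space $V$ over a division ring $D$.
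\item[ii)] $R$ has no uniform right ideal, and $Q(R)\cong\cQ_K$ as $K$-algebras.
\end{itemize}
In particular, two rings as in {\rm ii)} have isomorphic maximal right rings of quotients if and only if their extended centroids are isomorphic.
\end{thm}

\begin{proof}
In view of (Q3), we may assume that $Q=Q(R)$ has zero socle. By (Q1) we may replace $R$ by the subring $KR\subset Q$, which is prime and has countable dimension over $K$. We work over the field $K$.

By Proposition \ref{prop:typeIII}, Theorem \ref{thm:dense} applies to $R\subset S=Q$. Let $U$ and $T$ be the algebras it provides. Since $R\subset T\subset Q$, we have $Q(T)=Q$. Since $T$ is a right ring of quotients of the regular ring $U$, we also have $Q(T)=Q(U)\cong\cQ_K$. The last assertion follows because $K$ is the center of $\cQ_K$.
\end{proof}

\begin{rem}
Some countability hypothesis is needed. Von Neumann's continuous factor, the rank completion of $M_{2^\infty}(k)$, is a central simple, regular, self-injective algebra with zero socle (see \cite{Good,ACl}). It is its own maximal ring of quotients. It is directly finite, so it is not isomorphic to $\cQ_k$.
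\end{rem}

\section{Applications}

\begin{thm}\label{thm:simple}
Let $A$ be a central simple algebra of countable dimension. Then either $Q(A)$ is simple artinian, that is, $A$ is right Goldie, or $Q(A)\cong\cQ_k$. The second alternative holds whenever $A$ contains an infinite set of orthogonal idempotents.
\end{thm}

\begin{proof}
Each nonzero ideal of $Q(A)$ meets $A$, so $Q(A)$ is simple. If its socle is nonzero, it is therefore artinian, and has no infinite set of orthogonal idempotents. Otherwise apply Theorem \ref{thm:main}(ii).
\end{proof}

\begin{cor}\label{cor:absorb}
\leavevmode
\begin{itemize}
\item[i)] For every central simple algebra $A$ of countable dimension,
\[
Q(A\otimes L_2)\cong Q(A\otimes L_\infty)\cong Q(L_2)\cong\cQ_k.
\]
\item[ii)] Let $(E_i)$ be a nonempty finite or infinite sequence of countable graphs whose Leavitt path algebras are unital and purely infinite simple. Then $Q(\bigotimes_iL(E_i))\cong\cQ_k$.
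\end{itemize}
In particular, $Q(L_2)\cong Q(L_2\otimes L_2)\cong Q(L_{2-})\cong Q(L_\infty)$.
\end{cor}

\begin{proof}
Unital simple Leavitt path algebras are central \cite{APC}, and tensor products of central simple algebras are central simple. All the algebras in question contain infinite sets of orthogonal idempotents. Apply Theorem \ref{thm:simple}.
\end{proof}

\begin{cor}\label{cor:order}
Let $S$ be a central, purely infinite simple algebra of countable dimension with $[1]=0$ in $K_0(S)$. Then $S$ is both a right and a left ring of quotients of a subalgebra isomorphic to $M_{2^\infty}(k)$.
\end{cor}

\begin{proof}
Take $R=S$ in Theorem \ref{thm:dense}.
\end{proof}

\begin{exa}
Corollary \ref{cor:order} applies to $L_2$ and $L_{2-}$. It also applies to $S=A\otimes L_2$ for every central simple $A$ of countable dimension. Indeed, $S\cong S\oplus S$ as modules, so we need only check that $S$ is purely infinite simple. Let $b=\sum b_i\otimes w_i$, with the $w_i$ linearly independent and $b_1\ne0$. Proposition \ref{prop:frame} gives $(1\otimes y_1)b(1\otimes a)=b_1\otimes f$. Write $1=\sum_jp_jb_1q_j$ in $A$, and choose $s_j,t_j\in L_2$ with $t_jfs_l=\delta_{j,l}$. Then
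\[
\Big(\sum_jp_j\otimes t_j\Big)(b_1\otimes f)\Big(\sum_lq_l\otimes s_l\Big)=1.
\]
\end{exa}

\begin{exa}\label{exa:domain}
A domain has a uniform right ideal if and only if it is right Ore. So if $R$ is a countable domain which is not right Ore, and $K$ is its extended centroid, then $Q(R)\cong\cQ_K$. The Leavitt algebra $L_2$ over $K$ is a right ring of quotients of the free algebra $K\langle x,y\rangle$. Hence $Q(R)\cong Q(K\langle x,y\rangle)$.
\end{exa}

The subalgebra in Corollary \ref{cor:order} is not finitely generated, and its construction depends on an enumeration. This suggests the following question.

\begin{que}
Let $S$ be as in Corollary \ref{cor:order}, and assume that $S$ is finitely generated. Is $S$ a right ring of quotients of a subalgebra isomorphic to $L_2$?
\end{que}

\section{$K$-theory and Hochschild homology}

We next record the analogue of Kirchberg's embedding theorem, and the vanishing of the invariants compared in \cite{AC}. The argument is the usual swindle for infinite sum rings \cite{Wag}.

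\begin{prop}\label{prop:K}
Every algebra of countable dimension embeds in $\cQ_k$. Moreover, $K_*(\cQ_k)=0$ and $HH_*(\cQ_k)=0$.
\end{prop}

\begin{proof}
Write $\cQ=\cQ_k$ and $F=\cQ^{(\N)}$. By Proposition \ref{prop:typeIII}, every nonzero principal right ideal is isomorphic to $\cQ$. Thus $F$ embeds in $\cQ$, and its injective hull $\widehat F$, being a nonzero direct summand of $\cQ$, is isomorphic to $\cQ$. Since $\widehat F$ is nonsingular, every endomorphism of $F$ extends uniquely to $\widehat F$. We obtain embeddings
\[
\End_k(k^{(\N)})\subset\End_{\cQ}(F)\subset\End_{\cQ}(\widehat F)\cong\cQ.
\]
The first assertion follows by using the regular representation.

The diagonal left action of $\cQ$ on $F$ makes $\widehat F$ into a bimodule which is free of rank one on the right. By uniqueness of extensions, the bimodule isomorphism $F\cong\cQ\oplus F$ extends to a bimodule isomorphism $\widehat F\cong\cQ\oplus\widehat F$. So the endomorphism $\sigma$ which $\widehat F$ induces on $K$-theory, or on Hochschild homology, satisfies $\sigma=1+\sigma$. Both theories therefore vanish.
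\end{proof}

\section{$C^*$-algebras}

Let $A$ be a unital $C^*$-algebra. By \cite{Ham2} there is a monotone complete $C^*$-algebra $\overline A\supset A$, unique up to isomorphism, with the following two properties.
\begin{itemize}
\item[(M1)] Each self-adjoint $x\in\overline A$ is the supremum of $\{a\in A_{sa}:a\le x\}$.
\item[(M2)] No proper monotone closed $C^*$-subalgebra of $\overline A$ contains $A$.
\end{itemize}
One has $A\subset\overline A\subset I(A)$, and hence $I(\overline A)=I(A)$.

From now on $A$ is separable, simple and infinite-dimensional, and $M=\overline A$. Then $M$ is a countably decomposable $AW^*$-factor of type III \cite{Wri,SW}. Thus all its nonzero projections are equivalent, and none is minimal.

We use three standard facts about monotone complete algebras; see \cite{SW}. The supremum of an increasing sequence of projections is a projection. If $x_n\uparrow x$, then $yx_ny^*\uparrow yxy^*$. Finally, if $x\in pMp$ is self-adjoint, $\lambda$ is in its spectrum in $pMp$, and $\epsilon>0$, then $\|xq-\lambda q\|\le\epsilon$ for some nonzero projection $q\le p$.

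\begin{lem}\label{lem:base}
There is a sequence $(p_l)$ of nonzero projections of $M$ such that $\inf_l\|p_l-pp_l\|=0$ for every nonzero projection $p\in M$.
\end{lem}

\begin{proof}
Fix a countable dense subset of $A_{sa}$. For each $a$ in this set and each rational $\epsilon\in(0,1)$ such that $a\not\le1-\epsilon^2$, choose a nonzero projection $q$ with $qaq\ge(1-\epsilon^2)q$. Enumerate these projections as $(p_l)$.

Let $p\ne0$ and $\epsilon$ be given. By (M1) there is $a\in A_{sa}$ with $a\le p$ and $a\not\le1-\epsilon^2$. Subtracting a small positive scalar and approximating, we may take $a$ in the dense set. The corresponding projection $q$ satisfies $\|q-pq\|^2=\|q(1-p)q\|\le\epsilon^2$.
\end{proof}

The next lemma is the analogue of Lemma \ref{lem:matrix}.

\begin{lem}\label{lem:cmatrix}
Let $W\subset M$ be finite and $\epsilon>0$. There are a unital $*$-subalgebra $D\cong M_{2^r}(\C)$, $r\ge1$, and a nonzero projection $g\in D$ such that $\dist(wg,D)<\epsilon$ for all $w\in W$.
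\end{lem}

\begin{proof}
Let $V$ be the span of $W\cup\{1\}$. Cutting down successively by spectral projections, we can compress any finite set of elements of $M$ to approximate scalars. After passing to a subsequence, we thus find nonzero projections $f_n$ and a positive semidefinite form on $V$, with $\langle1,1\rangle=1$, such that
\[
\|f_nv^*v'f_n-\langle v,v'\rangle f_n\|\longrightarrow0\qquad(v,v'\in V).
\]
Choose a basis $(v_i)$ of $V$ in which $v_1=1,v_2,\dots,v_m$ are orthonormal and the remaining vectors are null. Then $\|v_if_n\|\to0$ for $i>m$.

Let $\rho_n$ be the row $(v_1f_n,\dots,v_mf_n)$. For large $n$, the matrix $\rho_n^*\rho_n$ is close to the unit of $M_m(f_nMf_n)$. The entries $c_1,\dots,c_m$ of $\rho_n(\rho_n^*\rho_n)^{-1/2}$ then satisfy $c_i^*c_j=\delta_{i,j}f_n$, and $c_i$ is as close to $v_if_n$ as we wish.

Replace $f_n$ by a proper nonzero subprojection $f$, and $c_i$ by $c_if$. The estimates persist, and now $1-\sum c_ic_i^*\ne0$. Choose $2^r>m$ and split this projection into $2^r-m$ nonzero projections. Each is equivalent to $f$, so we can extend the $c_i$ to a family with $c_i^*c_j=\delta_{i,j}f$ and $\sum_{i\le2^r}c_ic_i^*=1$. Let $D$ be the span of the $c_ic_j^*$, and put $g=c_1c_1^*$. Since $c_1$ is close to $f$, the element $v_ig$ is close to $c_ic_1^*$ if $i\le m$, and to $0$ if $i>m$.
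\end{proof}

\begin{thm}\label{thm:cstar}
Let $A$ be a separable, simple, unital, infinite-dimensional $C^*$-algebra, and let $U$ be the UHF algebra of type $2^\infty$. Then $\overline A\cong\overline U$ and $I(A)\cong I(U)$.
\end{thm}

\begin{proof}
Take $(p_l)$ as in Lemma \ref{lem:base}, and choose isometries $v_l\in M$ with $v_lv_l^*=p_l$. Let $(x_l)$ be a sequence containing all the $v_l$ and a dense subset of $A$.

If $U_n\subset M$ is a unital full matrix $*$-subalgebra, then $M=U_n\otimes M_n'$, where the commutant $M_n'$ of $U_n$ is isomorphic to a corner of $M$, and hence to $M$. Apply Lemma \ref{lem:cmatrix} in $M_n'$ to the matrix entries of $x_1,\dots,x_n$, and put $U_{n+1}=U_n\otimes D$. Starting from $U_1=\C$, we obtain a chain $(U_n)$ and nonzero projections $g_n\in U_{n+1}$, commuting with $U_n$, such that
\begin{equation}\label{eq:capture}
\dist(x_lg_n,U_{n+1})<2^{-n}\qquad(l\le n).
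\end{equation}
Identify $U$ with the norm closure of $\bigcup_nU_n$. We show that $U\subset M$ satisfies (M1) and (M2). This gives $M\cong\overline U$, and therefore $I(A)=I(M)\cong I(U)$.

The nonzero projections $v_lg_nv_l^*$ lie under $p_l$. By \eqref{eq:capture}, their distance to $U_{n+1}$ tends to $0$ as $n\to\infty$, so they are eventually close to projections of $U_{n+1}$. Together with Lemma \ref{lem:base}, this shows:
\begin{itemize}
\item[($*$)] For every nonzero projection $p\in M$ and every $\epsilon>0$, some $U_n$ contains a nonzero projection $q$ with $\|q-pq\|<\epsilon$.
\end{itemize}

To prove (M1), let $x,y\in M$ be self-adjoint, and assume that $y$ is an upper bound for $\{u\in U_{sa}:u\le x\}$. Suppose that $x\not\le y$. There are $\delta>0$ and a nonzero projection $p$ with $p(x-y)p\ge6\delta p$. Shrinking $p$, we may also assume that $\|pxp-\lambda p\|\le\delta$ for a real number $\lambda$. By ($*$) there is a nonzero projection $q\in U$ with
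\[
qxq\ge(\lambda-2\delta)q,\qquad qyq\le(\lambda-4\delta)q.
\]
Put $u=(\lambda-3\delta)q-N(1-q)$. With respect to $q$ and $1-q$, the diagonal entries of $x-u$ are bounded below by $\delta$ and $N-\|x\|$, and the other entries have norm at most $\|x\|$. Thus $u\le x$ for large $N$. But then $u\le y$, which contradicts the bound on $qyq$.

To prove (M2), let $B\subset M$ be a monotone closed $C^*$-subalgebra containing $U$. Fix $x=x_l$ and $j\ge l$. The $g_n$ commute with each other, so
\[
h_n=g_n\prod_{i=j}^{n-1}(1-g_i)\qquad(n\ge j)
\]
are orthogonal projections of $U$. Put $e_n=h_j+\dots+h_n$ and $p=1-\sup_ne_n$. Then $g_np=0$ for all $n\ge j$. If $p\ne0$, choose $q\in U_n$ as in ($*$) with $\epsilon=1$; we may take $n\ge j$. The product $g_nq$ is a nonzero projection, since $g_n$ commutes with the full matrix algebra $U_n$. On the other hand, $\|g_nq\|=\|g_n(q-pq)\|<1$. This contradiction shows that $e_n\uparrow1$.

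By \eqref{eq:capture} there are $u_n\in U$ with $\|xg_n-u_n\|<2^{-n}$. Put
\[
y=x-\sum_{n\ge j}(xg_n-u_n)h_n.
\]
Then $\|x-y\|\le2^{1-j}$, and $yh_n=u_nh_n\in U$ for all $n\ge j$. For each $\lambda\in\C$, the elements $(y+\lambda)e_n(y+\lambda)^*$ belong to $U$ and increase to $(y+\lambda)(y+\lambda)^*$. The latter element is therefore in $B$. Taking $\lambda=0,1,i$, we get $y\in B$. Letting $j\to\infty$, we get $x\in B$. Hence $B$ contains $A$, and so $B=M$ by property (M2) for $A\subset M$.
\end{proof}

\begin{cor}
The Cuntz algebras, the UHF algebras, the irrational rotation algebras and the reduced $C^*$-algebras of countable nonabelian free groups all have the same regular monotone completion and the same injective envelope.
\end{cor}

\begin{proof}
Each of them is separable, simple, unital and infinite-dimensional.
\end{proof}

\end{document}
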